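\documentclass{amsart}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\na}{\nabla}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\Ext}{\operatorname{Ext}}
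\newcommand{\End}{\operatorname{End}}
\newcommand{\At}{\operatorname{At}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[The K\"ahler variational Hodge conjecture]{Connections on complex tori and the K\"ahler variational Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the variational Hodge conjecture fails for compact K\"ahler manifolds. Over Shimura curves we construct smooth families of complex tori with compact K\"ahler total space, together with a Hodge class of degree four on the total space. This class is a combination of Chern characters of line bundles on a dense set of fibres, and it is not a combination of Chern characters of coherent sheaves on the very general fibre. The proof rests on an inequality of Bogomolov type for tori with dense foliations, in which equality forces projective flatness.
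\end{abstract}

\maketitle

\section{Introduction}

In \cite{bloch} Bloch uses semiregularity to attack Grothendieck's variational Hodge conjecture \cite{Gr}, according to which a flat cohomology class in a smooth projective family is algebraic on every fibre as soon as it is algebraic on one. Buchweitz and Flenner \cite{BF} extend the method to a coherent sheaf $\sF$ on a complex manifold $X$, by means of the map
\[ \sigma\colon \Ext^2_X(\sF,\sF)\to \prod_{q\ge 0}H^{q+2}(X,\Omega_X^q),\qquad
\sigma(c)=\Tr(\exp(-\At(\sF))\circ c)\,.\]
Roughly speaking, $\sigma$ sends the obstruction to deforming $\sF$ to the obstruction for $\ch(\sF)$ to remain of Hodge type, so that the conjecture holds for $\ch(\sF)$ when $\sigma$ is injective. This principle is at the basis of Markman's work on Weil classes \cite{Ma}; a very general form of it is given by Perry \cite{Pe}.

The construction of $\sigma$ makes no use of projectivity. The same is true of its $L_\infty$ liftings, due to Lepri and Manetti \cite{LM} for $q=1$ and to Bandiera, Lepri and Manetti \cite{BLM} for every $q$, see also \cite{Pri}. To deduce from them that $\sigma$ annihilates obstructions, the only Hodge theoretic input is the degeneration of the Hodge to de Rham spectral sequence. It is therefore natural to ask whether the conjecture itself belongs to K\"ahler geometry. Let us call a rational class of degree $2p$ \emph{analytic} if it is a $\Q$-linear combination of classes $\ch_p(\sF)$ of coherent sheaves. The question is whether the following statement holds.

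\medskip
\noindent\textbf{K\"ahler variational Hodge conjecture.} \emph{Let $f\colon \sX\to S$ be a holomorphic submersion of compact connected K\"ahler manifolds and let $\alpha\in H^{2p}(\sX,\Q)$. If $\alpha$ is analytic on one fibre, then it is analytic on every fibre.}
\medskip

For $\sX$ projective this is Grothendieck's conjecture over a complete base, and for $p=1$ it follows from the theorem of the fixed part and the Lefschetz theorem on $(1,1)$-classes.

The closest earlier result is Voisin's counterexample to the K\"ahler version of the absolute Hodge conjecture \cite{Vo}. Her tori are deformations of abelian varieties on which the relevant classes are algebraic, so the variational statement fails over a disc if only the fibres are required to be K\"ahler. However, such a family has no flat K\"ahler class, that is, nothing playing the role of the polarisation. In fact, when the total space is compact K\"ahler, an abelian variety never deforms to a non-algebraic torus (Proposition~\ref{prop.projective}). Moreover, Campana \cite{Ca} proves that such a family is isotrivial if its fibres are non-projective irreducible hyperk\"ahler manifolds or sufficiently general tori.

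The aim of this paper is to show that the statement is nevertheless false, and that it remains false if the class is assumed to be analytic on a dense set of fibres. Our main results are:

\begin{theorem}[=Theorem~\ref{thm.main}]\label{thm.intro1}
For every $d\ge 2$ there exist a compact K\"ahler manifold $\sX$, a holomorphic submersion $f\colon \sX\to C$ onto a smooth projective curve whose fibres $X_t$ are complex tori of dimension $2d$, and a Hodge class $\alpha\in H^4(\sX,\Q)$, nonzero on every fibre, such that:
\begin{enumerate}
\item for $t$ in a dense subset of $C$, the class $\alpha|_{X_t}$ is a $\Q$-linear combination of classes $\ch_2(L)$ of holomorphic line bundles;
\item for $t$ outside a countable subset of $C$, every coherent sheaf $\sF$ on $X_t$ has $\ch_p(\sF)=0$ for $0<p<2d$.
\end{enumerate}
\end{theorem}

Nothing is gained by starting from subvarieties, as Bloch does, instead of sheaves.

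\begin{theorem}[=Corollary~\ref{cor.cycles}]
There exist a smooth family of complex tori over a projective curve, with compact K\"ahler total space, and a Hodge class on the total space which is a $\Q$-linear combination of classes of subtori on one fibre and is not analytic on the very general fibre.
\end{theorem}

Voisin's criterion for the vanishing of Chern classes requires the Hodge classes of degree four to be orthogonal to $\omega^{\dim X-2}$ for some K\"ahler class $\omega$. It cannot be applied here, because our $\alpha$ can be represented by a nonzero strongly positive form. We replace it with an inequality for the discriminant of a stable sheaf on a torus with complementary dense foliations (Theorem~\ref{thm.inequality}). In the equality case the curvature of the Hermitian Yang--Mills connection splits along the foliations, and the density of the leaves then forces its trace-free part to vanish. This inequality also holds on abelian varieties of dimension $2d$ with real multiplication by a field of degree $d$.

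Several ingredients come from earlier work. The reduction to stable sheaves and the use of the theorem of Bando and Siu \cite{BS} follow \cite{Vo}. The idea of deducing pointwise restrictions on the curvature from the position of $c_2$ in cohomology is that of Verbitsky's theory of hyperholomorphic bundles \cite{Ve}. Our families are obtained from the abelian schemes of Shimura \cite{Sh} by changing the complex structure on the unitary part of the local system; for deformations of K\"ahler families of tori in general see \cite{Cl}.

We stress that Grothendieck's conjecture for projective families is neither proved nor disproved here. What we show is that a proof has to use the rationality of the polarisation, and not only its flatness and positivity. For instance, the Hodge conjecture for CM abelian varieties has been announced in \cite{OAI}. It makes every flat Hodge class on a Shimura family algebraic on a dense set of fibres, and by Theorem~\ref{thm.intro1} no argument valid for K\"ahler families can pass from this to the very general fibre.

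\subsection{Notation}
The Chern character of a coherent sheaf on a compact complex manifold is taken in rational cohomology \cite{AH}; it is additive on exact sequences and compatible with derived pull-back. We identify the cohomology of a complex torus $X=V/\Lambda$ with the algebra of constant forms on $V$. If $\dim X=n$ and $Z\subset X$ is finite, the restriction $H^m(X,\R)\to H^m(X\setminus Z,\R)$ is injective for $m<2n$.

\bigskip
\section{Connections and dense foliations}
\label{sec.connections}

\begin{definition}
A \emph{dense splitting} of a complex torus $X=V/\Lambda$ is a decomposition $V=V_1\oplus\cdots\oplus V_d$, with $d\ge 2$, into complex subspaces of dimension $2$, each of which has dense image in $X$.
\end{definition}

In this section we fix a torus $X$ of dimension $n=2d$ with a dense splitting. We choose a constant K\"ahler form $\omega_k$ on every $V_k$, consider it as a form on $V$, and set
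\[ \omega=\sum_k\omega_k,\qquad \nu_k=\frac{1}{2}\,\omega_k^2,\qquad
\eta=\sum_{k<l}\omega_k\,\omega_l\prod_{m\ne k,l}\nu_m\,.\]
The form $\eta$ has degree $2n-4$. Each of its terms is divisible by $\omega_k$, and therefore
\begin{equation}\label{equ.orthogonal}
\nu_k\wedge\eta=0\qquad\text{for every }k\,.
\end{equation}

\begin{lemma}\label{lem.stokes}
Let $Z\subset X$ be finite and let $\beta$ be a smooth, closed and integrable $4$-form on $U=X\setminus Z$, cohomologous on $U$ to a constant form $b$. Then $\int_U\beta\wedge\eta=\int_Xb\wedge\eta$.
\end{lemma}

\begin{proof}
Near every $z\in Z$ write $\eta=d\gamma_z$ with $|\gamma_z(x)|=O(|x-z|)$. Choose a function $\rho_{z,\epsilon}$ with values in $[0,1]$, supported in the ball of radius $\epsilon$ around $z$, equal to $1$ near $z$ and with $|d\rho_{z,\epsilon}|=O(1/\epsilon)$. The forms $\eta_\epsilon=\eta-\sum_z d(\rho_{z,\epsilon}\gamma_z)$ are closed and compactly supported in $U$, hence $\int_U(\beta-b)\wedge\eta_\epsilon=0$. They are uniformly bounded and converge to $\eta$ at every point of $U$ as $\epsilon\to 0$. We conclude by dominated convergence.
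\end{proof}

Let $E$ be a Hermitian holomorphic vector bundle on $U=X\setminus Z$, with $Z$ finite. We denote by $\na$ the connection on $\End(E)$ induced by the Chern connection, and by $F$ the \emph{trace-free part} of the curvature of $E$. It is a $(1,1)$-form with values in the skew-Hermitian endomorphisms, on which we use the scalar product $\langle a,b\rangle=-\Tr(ab)$. For constant vector fields $u,v,w$ we have
\begin{equation}\label{equ.bianchi}
[\na_v,\na_w]=[F(v,w),-],\qquad \na_uF(v,w)+\na_vF(w,u)+\na_wF(u,v)=0\,.
\end{equation}
The splitting of $V$ gives a decomposition into forms of type $(1,1)$
\[ F=\sum_kF_k+\sum_{k<l}F_{kl},\]
where $F_k$ and $F_{kl}$ are the components in $\bigwedge^2V_k^\vee$ and $V_k^\vee\otimes V_l^\vee$ respectively. We define skew-Hermitian endomorphisms $s_k$ by $F_k\wedge\omega_k=s_k\nu_k$. Then $F$ is primitive with respect to $\omega$ if and only if $\sum_ks_k=0$.

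\begin{lemma}\label{lem.pointwise}
If $F$ is primitive, then
\[ \Tr(F\wedge F)\wedge\eta=\Big(\sum_{k<l}|F_{kl}|^2+\sum_k|s_k|^2\Big)\,\nu_1\cdots\nu_d\,.\]
\end{lemma}

\begin{proof}
The term of $\eta$ with indices $k<l$ pairs only with the component of $F\wedge F$ that has degree $2$ on $V_k$ and degree $2$ on $V_l$, namely
\[ F_k\wedge F_l+F_l\wedge F_k+F_{kl}\wedge F_{kl}\,.\]
For the first two summands we have
\[ \Tr(F_k\wedge F_l+F_l\wedge F_k)\,\omega_k\omega_l=-2\langle s_k,s_l\rangle\,\nu_k\nu_l\,.\]
For the third, write $F_{kl}=\sum_a\phi_a e_a$, where the $e_a$ form an orthonormal basis of the skew-Hermitian endomorphisms. Every $\phi_a$ is a real $(1,1)$-form in $V_k^\vee\otimes V_l^\vee$. Hence it is primitive on $V_k\oplus V_l$ and satisfies $\phi_a\nu_k=\phi_a\nu_l=0$. By the Hodge--Riemann relations
\[ \phi_a^2\,\omega_k\omega_l=\frac12\,\phi_a^2\,(\omega_k+\omega_l)^2=-|\phi_a|^2\,\nu_k\nu_l,\]
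and so $\Tr(F_{kl}\wedge F_{kl})\,\omega_k\omega_l=|F_{kl}|^2\nu_k\nu_l$. Finally, $\sum_k s_k=0$ gives
$-2\sum_{k<l}\langle s_k,s_l\rangle=\sum_k|s_k|^2$.
\end{proof}

So far we have not used the density of the leaves. It enters in the next lemma, which is the key point of the paper.

\begin{lemma}\label{lem.parallel}
Assume that $F_{kl}=0$ for all $k<l$ and that $s_k=0$ for all $k$. Then the endomorphism $F(v,v')$ is parallel on $U$ for all $v,v'\in V$.
\end{lemma}

\begin{proof}
We may assume that $v,v'$ belong to the same $V_k$. Let $W$ be the real vector space of sections of $\End(E)$ spanned by
\[ \na_{v_1}\cdots\na_{v_m}F(v,v'),\qquad m\ge 0,\quad v_1,\ldots,v_m,v,v'\in V_k\,.\]
Let $w\in V_l$ with $l\ne k$. Since the mixed components of $F$ vanish, \eqref{equ.bianchi} shows that $\na_w$ commutes with $\na_v$ and annihilates $F(v,v')$, for all $v,v'\in V_k$. Thus $\na_wW=0$.

For $a,b\in W$, the function $\langle a,b\rangle$ on $U$ is then annihilated by every $w\in V_l$. The preimage of $Z$ in an affine subspace $x+V_l$ is discrete, so that its complement is connected and has dense image in $X$. Therefore $\langle a,b\rangle$ is constant on $U$. This has two consequences. First, evaluation at a point is injective on $W$, so that $W$ is a finite dimensional Euclidean space. Second, the operators $\na_v\colon W\to W$, for $v\in V_k$, are skew-symmetric.

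Choose an oriented orthonormal basis $e_1,\ldots,e_4$ of the real vector space $V_k$ and set
\[ A_a=\na_{e_a}|_W,\qquad f_{ab}=F(e_a,e_b)\in W,\qquad G_{ab}=[A_a,A_b]=[f_{ab},-]|_W\,.\]
The form $F_k$ is primitive of type $(1,1)$, hence anti-self-dual:
\begin{equation}\label{equ.asd}
f_{12}+f_{34}=f_{13}+f_{42}=f_{14}+f_{23}=0\,.
\end{equation}
The operators $G_{ab}$ satisfy the same relations, and the Jacobi identity gives
\begin{align*}
-\Tr_W(G_{12}^2+G_{13}^2+G_{14}^2)&=\Tr_W(G_{12}G_{34}+G_{13}G_{42}+G_{14}G_{23})\\
&=\Tr_W\big(A_1([A_2,G_{34}]+[A_3,G_{42}]+[A_4,G_{23}])\big)=0\,.
\end{align*}
Being skew-symmetric, all the $G_{ab}$ vanish; in other words, the operators $A_a$ commute.

The Bianchi identity reads $A_af_{bc}+A_bf_{ca}+A_cf_{ab}=0$. Together with \eqref{equ.asd} it gives the Yang--Mills equation $\sum_aA_af_{ab}=0$. Hence
\[ \sum_aA_a^2f_{bc}=-A_b\sum_aA_af_{ca}-A_c\sum_aA_af_{ab}=0\,.\]
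Taking the scalar product with $f_{bc}$ we get $\sum_a|A_af_{bc}|^2=0$. Thus $f_{bc}$ is parallel also in the directions of $V_k$.
\end{proof}

We use the following theorem of Bando and Siu \cite{BS}. \emph{Let $\sE$ be a reflexive sheaf on a compact K\"ahler manifold $(X,\omega)$, slope stable with respect to $\omega$. On the open set where $\sE$ is locally free there is a smooth Hermitian--Einstein metric with square integrable curvature.} The Einstein condition implies that the trace-free part of the curvature is primitive.

\begin{theorem}\label{thm.inequality}
Let $X$ be a complex torus with a dense splitting, and let $\sE$ be an $\omega$-stable reflexive sheaf of rank $r$, locally free outside a finite set $Z$. Then its discriminant $\Delta(\sE)=c_1(\sE)^2-2r\ch_2(\sE)$ satisfies
\[ \int_X\Delta(\sE)\wedge\eta\ge 0\,.\]
If equality holds, then $\sE$ is projectively flat on $X\setminus Z$.
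\end{theorem}

\begin{proof}
Give $E=\sE|_U$ the metric of Bando and Siu. The form $\frac{r}{4\pi^2}\Tr(F\wedge F)$ is closed and integrable, and it represents the restriction of $\Delta(\sE)$ to $U$. The inequality follows from Lemmas~\ref{lem.stokes} and~\ref{lem.pointwise}.

If equality holds, then all the $F_{kl}$ and $s_k$ vanish. By Lemma~\ref{lem.parallel} every $F(v,v')$ is a parallel, hence holomorphic, endomorphism of $E$. It extends across $Z$ because $\sE$ is reflexive, and it is a scalar because $\sE$ is stable. Being trace-free, it is zero.
\end{proof}

\begin{remark}
Without the density assumption the second assertion is false. On a product of two-dimensional tori, equality holds for every external tensor product of stable bundles.
\end{remark}

We now apply the theorem to tori with few Hodge classes.

\begin{lemma}\label{lem.subvarieties}
Assume that every Hodge class of $X$ belongs to the algebra $\R[\nu_1,\ldots,\nu_d]$. Then every proper closed analytic subset of $X$ is finite.
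\end{lemma}

\begin{proof}
Let $Y\subset X$ be irreducible of dimension $m>0$. For $I=(i_1,\ldots,i_d)$, with $0\le i_k\le 2$ and $\sum i_k=m$, set $\omega^I=\prod_k\omega_k^{i_k}$. If some $i_k$ is equal to $1$, then $\int_Y\omega^I=\int_X[Y]\wedge\omega^I=0$, because $[Y]$ is a polynomial in the $\nu_k$.

Let $T\subset V$ be the tangent space at a smooth point of $Y$ and let $\xi$ be a unit generator of $\bigwedge^m_\C T$. Write $\xi=\sum_I\xi_I$ with $\xi_I\in\bigotimes_k\bigwedge^{i_k}_\C V_k$. Up to a positive constant, $\omega^I|_T$ is $|\xi_I|^2$ times the volume form of $T$. Hence $\xi_I=0$ whenever some $i_k$ is equal to $1$, and $\xi$ is fixed by $\prod_k\SL(V_k)$. It follows that $T$ is stable under this group, so it is the sum of some of the $V_k$.

By continuity, the same $V_k$ occur at every smooth point of $Y$. Then $Y$ contains the image of an open subset of a translate of some $V_k$, and by analytic continuation it contains the image of the whole translate. This is dense, and therefore $Y=X$.
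\end{proof}

\begin{corollary}\label{cor.vanishing}
Let $X$ be a complex torus of dimension $n$ with a dense splitting, and assume that every Hodge class of $X$ belongs to $\R[\nu_1,\ldots,\nu_d]$. Then $\ch_p(\sF)=0$ for every coherent sheaf $\sF$ on $X$ and every $0<p<n$.
\end{corollary}

\begin{proof}
As in \cite{Vo} we use induction on the rank $r$ of $\sF$. By Lemma~\ref{lem.subvarieties}, $\sF$ is locally free on the complement $U$ of a finite set, and it is sufficient to prove that $\ch(\sF)|_U=r$. This is clear for $r=0$. If $\sF$ has a coherent subsheaf of rank strictly between $0$ and $r$, it follows by additivity and induction.

In the remaining case $\sE=\sF^{\vee\vee}$ has no such subsheaf either, so it is $\omega$-stable; moreover $\sE|_U=\sF|_U$. By assumption $c_1(\sE)=0$ and $\Delta(\sE)$ is a linear combination of the $\nu_k$. By \eqref{equ.orthogonal}, equality holds in Theorem~\ref{thm.inequality}. Thus $\sE|_U$ is projectively flat, and $\ch(\sE)|_U=r\exp(c_1(\sE)/r)|_U=r$.
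\end{proof}

\bigskip
\section{From quaternion algebras to K\"ahler families of tori}
\label{sec.families}

Let $K$ be a totally real field of degree $d\ge 2$, with real embeddings $\iota_1,\ldots,\iota_d$. Let $B$ be a quaternion algebra over $K$ which is split at $\iota_1$ and ramified at the other real places. Thus
\[ V:=B\otimes_\Q\R=V_1\oplus\cdots\oplus V_d,\qquad V_1=M_2(\R),\qquad V_k=\mathbb{H}\quad(k\ge 2).\]
We write $x_k$ for the components of $x\in V$, we denote by $x\mapsto\overline{x}$ the standard involution, and we set $\trd(x)=x+\overline{x}$. An element is \emph{pure} if $\trd(x)=0$.

Fix a maximal order $\Lambda\subset B$ and a torsion-free subgroup $\Gamma$ of finite index in its group of elements of reduced norm $1$. Through $V_1$, the group $\Gamma$ acts freely and properly discontinuously on the upper half plane $\h$. Since $B$ is a division algebra, the Shimura curve $C=\Gamma\backslash\h$ is compact \cite{Sh}.

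\begin{lemma}\label{lem.dense}
Let $M$ be a finite dimensional $K$-vector space and let $M'\subset M$ be a $\Q$-subspace. If $M'\otimes_\Q\R$ contains $M\otimes_{K,\iota_k}\R$ for some $k$, then $M'=M$. In particular, every $V_k$ has dense image in $V/\Lambda$.
\end{lemma}

\begin{proof}
Every nonzero $\Q$-linear form on $M$ is $\Tr_{K/\Q}\circ\lambda$ for a nonzero $K$-linear form $\lambda$. Its restriction to $M\otimes_{K,\iota_k}\R$ is the scalar extension of $\lambda$, which is nonzero. This proves the first assertion. The second follows, since the closure of the image of $V_k$ is the image of a rational subspace containing $V_k$.
\end{proof}

For $\tau\in\h$ define $\ell_\tau\colon\R^2\to\C$ by $\ell_\tau(v)=v_1-\tau v_2$, and let $j_\tau\in M_2(\R)$ be the complex structure such that $\ell_\tau\circ j_\tau=i\ell_\tau$. For $g\in\SL_2(\R)$ with second row $(g_{21},g_{22})$ we have
\begin{equation}\label{equ.automorphy}
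\ell_{g\tau}(gv)=(g_{21}\tau+g_{22})^{-1}\ell_\tau(v),\qquad j_{g\tau}=gj_\tau g^{-1}\,.
\end{equation}
Let $Q=(S^2)^{d-1}$ be the set of tuples $q=(q_2,\ldots,q_d)$ of pure quaternions of norm $1$. For $(\tau,q)\in\h\times Q$ we denote by $X_{\tau,q}$ the torus $V/\Lambda$ with the complex structure
\[ J_{\tau,q}(x_1,\ldots,x_d)=(j_\tau x_1,\;x_2q_2,\;\ldots,\;x_dq_d)\,.\]
Notice that we multiply on the left in the first factor and on the right in the others. By Lemma~\ref{lem.dense}, the $V_k$ give a dense splitting of $X_{\tau,q}$.

For a fixed $q$, we give $\h\times V$ the following complex structure. On $V_k$, for $k\ge2$, it is right multiplication by $q_k$. On $\h\times V_1$ we take as holomorphic coordinates $\tau,\ell_\tau(v'),\ell_\tau(v'')$, where $v',v''$ are the columns of $x_1$. By \eqref{equ.automorphy}, the group $\Gamma\ltimes\Lambda$ acts holomorphically on $\h\times V$ by
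\[ (\tau,x)\mapsto(\gamma_1\tau,\;\gamma x+\lambda)\,.\]
The quotient is a compact complex manifold $\sX_q$, with a holomorphic submersion $f\colon\sX_q\to C$ whose fibres are the tori $X_{\tau,q}$.

Consider the constant $2$-forms on $V$
\[ \omega_1=dv_2'\wedge dv_1'+dv_2''\wedge dv_1'',\qquad
\omega_k(x,y)=\operatorname{Re}(\overline{x_kq_k}\,y_k)\quad(k\ge2)\,.\]
The volume forms $\nu_k=\omega_k^2/2$ do not depend on $q$. Let $N$ be the $\Q$-vector space of the forms $\Tr_{K/\Q}\circ\delta$, where $\delta\colon B^4\to K$ is $K$-multilinear and alternating. It has dimension $d$ and
\[ N\otimes_\Q\R=\R\nu_1\oplus\cdots\oplus\R\nu_d\,.\]

\begin{lemma}\label{lem.kaehler}
For every $q\in Q$ the manifold $\sX_q$ is K\"ahler, and every element of $N$ defines a Hodge class in $H^4(\sX_q,\Q)$.
\end{lemma}

\begin{proof}
Every $\omega_k$ is invariant under left multiplication by elements of reduced norm $1$, and hence descends to a closed form on $\sX_q$. For $k\ge 2$ it is clearly semipositive of type $(1,1)$. If $v$ is a column of $x_1$ and $z=\ell_\tau(v)$, then $\varphi=dv_1-\tau\,dv_2=dz+v_2\,d\tau$ has type $(1,0)$ on $\h\times V$, and
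\[ dv_2\wedge dv_1=\frac{i}{2\operatorname{Im}\tau}\,\varphi\wedge\overline{\varphi}\,.\]
Thus $\omega_1$ is also semipositive of type $(1,1)$ on the total space. The sum of the $\omega_k$ is positive on the fibres, and adding the pull-back of a K\"ahler form of $C$ we obtain a K\"ahler form on $\sX_q$.

It follows that every $\alpha\in N$ is a closed $(2,2)$-form on $\sX_q$, and it remains to see that its class is rational. Let $\mu\colon\sX_q\to\sX_q$ be fibrewise multiplication by $2$, so that $\mu^*\alpha=16\alpha$. Since $\mu^*$ acts as $2^b$ on $H^a(C,R^bf_*\Q)$, the Leray spectral sequence shows that restriction to a fibre is injective on $\ker(\mu^*-16)\subset H^4(\sX_q,\R)$. This subspace and the restriction map are defined over $\Q$, and the restriction of $\alpha$ is rational. Hence $\alpha$ is rational.
\end{proof}

We call $\tau\in\h$ \emph{special} if $j_\tau$ is a real multiple of $u_1$ for some pure $u\in B$. Every trace-free real matrix with positive determinant is a real multiple of $j_\tau$, where $\tau$ is its fixed point in $\h$. Since the pure elements of $B$ have dense image among the trace-free matrices, the special points are dense in $\h$.

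\begin{lemma}\label{lem.special}
If $\tau$ is special then, for every $q\in Q$, each element of $N$ is a $\Q$-linear combination of classes $\ch_2(L)$ of holomorphic line bundles on $X_{\tau,q}$.
\end{lemma}

\begin{proof}
Let $u$ be as in the definition of special point. For $a\in K$ consider the rational bilinear form
\[ \Theta_a(x,y)=\Tr_{K/\Q}\big(a\trd(\overline{x}uy)\big)=\sum_k\iota_k(a)\,\theta_k(x,y),\]
where $\theta_k(x,y)=\trd(\overline{x_k}\,u_ky_k)$. The form $\theta_k$ is alternating because $\overline{x}ux$ is pure, and it is nondegenerate on $V_k$. It is also invariant under $J_{\tau,q}$. For $k=1$ this holds because $\overline{j_\tau}=j_\tau^{-1}$ commutes with $u_1$; for $k\ge2$ it holds because $\trd$ is invariant under conjugation by $q_k$.

Hence every $\Theta_a$ is a rational $(1,1)$-class, and every $\theta_k$ is a real linear combination of first Chern classes of line bundles. Let $P\subset H^4(X_{\tau,q},\Q)$ be the span of the classes $\ch_2(L)=c_1(L)^2/2$; it contains every product $c_1(L)c_1(L')$. Since $\theta_k^2$ is a nonzero multiple of $\nu_k$, we get $N\otimes\R\subset P\otimes\R$, and so $N\subset P$.
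\end{proof}

\begin{lemma}\label{lem.general}
There is a dense subset of $q\in Q$ with the following property: for all but countably many $\tau\in\h$, every Hodge class of $X_{\tau,q}$ belongs to $\R[\nu_1,\ldots,\nu_d]$.
\end{lemma}

\begin{proof}
Let endomorphisms of $V$ act on constant forms as derivations. A rational form $c$ is a Hodge class on $X_{\tau,q}$ if and only if $J_{\tau,q}\cdot c=0$.

Suppose first that this holds for all $(\tau,q)$, and let $\g\subset\End_\Q(B)$ be the annihilator of $c$. Then $\g\otimes\R$ contains every $J_{\tau,q}$. Changing the sign of a single $q_k$ and subtracting, we see that it contains the right multiplications by pure elements of $V_k$, for $k\ge2$. It then contains the left multiplications by the $j_\tau$, which span the pure elements of $V_1$.

We apply Lemma~\ref{lem.dense} to the space of pure elements of $B$, once for right and once for left multiplications. It shows that $\g$ contains the left and the right multiplications by all pure elements. Thus $\g\otimes\R$ contains $\bigoplus_k\mathfrak{so}(V_k)$, where $V_k$ is equipped with the reduced norm. The only invariants of $\mathfrak{so}(V_k)$ in $\bigwedge^*V_k^\vee$ are in degrees $0$ and $4$, and therefore $c\in\R[\nu_1,\ldots,\nu_d]$.

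Now let $c$ be one of the countably many rational forms outside this algebra. By the above there is $\tau_c\in\h$ such that the real analytic map $q\mapsto J_{\tau_c,q}\cdot c$ is not identically zero on the connected manifold $Q$. By Baire's theorem, the points $q$ at which none of these maps vanishes are dense. For such a $q$, the Hodge locus of each $c$ in the holomorphic family $\{X_{\tau,q}\}_{\tau\in\h}$ is a proper complex analytic subset of $\h$, hence countable.
\end{proof}

\bigskip
\section{Hodge classes and deformations of coherent sheaves}

We can now prove the results stated in the introduction. Fix $q$ as in Lemma~\ref{lem.general}, write $\sX=\sX_q$, and denote by $X_t$ the fibre over $t\in C$. We call $t$ special if it is the image of a special point of $\h$.

\begin{theorem}\label{thm.main}
The manifold $\sX$ is compact K\"ahler, and every nonzero $\alpha\in N$ is a Hodge class in $H^4(\sX,\Q)$ which is nonzero on every fibre. Moreover:
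\begin{enumerate}
\item for $t$ in the dense set of special points, $\alpha|_{X_t}$ is a $\Q$-linear combination of classes $\ch_2(L)$ of holomorphic line bundles;
\item for $t$ outside a countable set, every coherent sheaf $\sF$ on $X_t$ has $\ch_p(\sF)=0$ for $0<p<2d$; in particular $\alpha|_{X_t}$ is not analytic.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion is Lemma~\ref{lem.kaehler}, together with the fact that a nonzero constant form on a torus is not exact. Item (1) is Lemma~\ref{lem.special}. Item (2) follows from Lemma~\ref{lem.general} and Corollary~\ref{cor.vanishing}.
\end{proof}

Taking $d=2$ and the product with a projective space, we obtain counterexamples with $p=2$ in every fibre dimension at least $4$. Indeed, the restriction of an analytic class to a slice $X_t\times\{\text{point}\}$ is analytic.

\begin{corollary}\label{cor.cycles}
Let $0\in C$ be a special point and let $n=2d$. On the total space of the family $X_0\times\sX\to C$ there is a Hodge class $\gamma$ of degree $2n$ with the following properties. Its restriction to $X_0\times X_0$ is a $\Q$-linear combination of classes of subtori, and its restriction to $X_0\times X_t$ is not analytic for $t$ outside a countable set.
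\end{corollary}

\begin{proof}
Every algebraic integer $a\in K$ is an endomorphism of $X_0$. It acts on the summand $\bigotimes_k\bigwedge^{i_k}V_k^\vee$ of $H^*(X_0,\R)$ as multiplication by $\prod_k\iota_k(a)^{i_k}$. Let $R$ be the $\Q$-algebra spanned by the operators $a^*$. The above characters are distinct, hence linearly independent, so $R\otimes\R$ is spanned by the projectors onto these summands.

Thus $R$ is a product of fields, and the annihilator of the $R$-module $N$ is generated by an idempotent $1-\pi$. Since $N\otimes\R$ is a sum of some of the summands, $\pi\in R$ is a projector of $H^*(X_0,\Q)$ with image $N$. As a correspondence, $\pi$ is a $\Q$-linear combination of the subtori $\{(ax,x)\}\subset X_0\times X_0$. Its class has the form $\sum_i\beta_i\otimes\alpha_i$, where the $\alpha_i$ are a basis of $N$ and the $\beta_i$ are Hodge classes of degree $2n-4$. By Lemma~\ref{lem.kaehler}, the same formula defines a Hodge class $\gamma$ on $X_0\times\sX$.

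Let $p_1,p_2$ be the projections of $X_0\times X_t$ and let $\gamma_t$ be the restriction of $\gamma$ to this fibre. For $\alpha\in N$ we have
\begin{equation}\label{equ.transport}
p_{2*}\big(p_1^*(\alpha|_{X_0})\cdot\gamma_t\big)=\alpha|_{X_t}\,.
\end{equation}
The product of an analytic class with $c_1(L)$ is analytic, because $\ch_p(\sF)c_1(L)$ is the linear coefficient of the polynomial $m\mapsto\ch_{p+1}(\sF\otimes L^m)$. The map $p_{2*}$ also preserves analytic classes: the relative tangent bundle is trivial, so the Riemann--Roch theorem for proper holomorphic maps \cite{Le} gives
\[ p_{2*}\ch(\sF)=\sum_i(-1)^i\ch(R^ip_{2*}\sF)\,.\]
If $\gamma_t$ is analytic, then Lemma~\ref{lem.special} and \eqref{equ.transport} show that $\alpha|_{X_t}$ is analytic. By Theorem~\ref{thm.main} this happens for at most countably many $t$.
\end{proof}

The semiregularity theorem concerns sheaves whose entire Chern character remains of Hodge type. This stronger assumption can also be met, and by a vector bundle.

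\begin{example}
Let $K=\Q(\sqrt m)$, with $m>1$ a squarefree integer, and let $0\in C$ be special. After replacing $u$ by an integer multiple, there are line bundles $L,M$ on $X_0$ with
\[ c_1(L)=\Theta_1=\theta_1+\theta_2,\qquad c_1(M)=\Theta_{\sqrt m}=\pm\sqrt m\,(\theta_1-\theta_2)\,.\]
The bundle $\sE=(L\oplus L^{-1})^{\oplus m}\oplus M\oplus M^{-1}$ has $\ch_1(\sE)=\ch_3(\sE)=0$, while
\[ \ch_2(\sE)=2m(\theta_1^2+\theta_2^2)\]
is a nonzero element of $N$. Hence $\ch(\sE)$ is invariant under monodromy and of Hodge type over the whole curve $C$. Nevertheless, no nonzero multiple of $\ch(\sE)$ is the Chern character of a bounded complex of coherent sheaves on the very general fibre.
\end{example}

\bigskip
\section{Comparison with the algebraic case}

Our families are limits of algebraic families for which the conjecture holds for the classes in $N$.

\begin{remark}
Let $b\in B$ be pure with $b^2$ totally negative, and set $q_k=b_k/|b_k|$ for $k\ge 2$. The points $q$ obtained in this way are dense in $Q$. The forms $\psi_k(x,y)=\trd(b_k\overline{x_k}y_k)$ are alternating, $\Gamma$-invariant and of type $(1,1)$ on every $X_{\tau,q}$, and $\psi_k$ is definite on $V_k$. Thus the rational form $\sum_k\iota_k(a)\psi_k$ is a polarisation of $\sX_q\to C$ when $a\in K$ has suitable signs. The proof of Lemma~\ref{lem.special}, with $\psi_k$ in place of $\theta_k$, shows that the elements of $N$ are algebraic on \emph{every} fibre of this family.
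\end{remark}

It is natural to ask for a counterexample in which the special fibre is projective. The following proposition shows that, for families of tori, such an example would have only projective fibres.

\begin{proposition}\label{prop.projective}
Let $f\colon\sX\to S$ be a holomorphic submersion of compact connected K\"ahler manifolds whose fibres are complex tori. If one fibre is projective, then every fibre is projective.
\end{proposition}

\begin{proof}
We use the theorem of the fixed part: for a submersion of compact K\"ahler manifolds, the monodromy invariant classes of a fibre are the restrictions of classes of the total space \cite{De}. In particular they form a Hodge substructure which is independent of the fibre.

Let $X_0$ be projective, with polarisation $h$, and let $J$ be the complex structure of $H=H_1(X_0,\R)$. A K\"ahler class of $\sX$ gives a monodromy invariant constant K\"ahler form $\omega$ on $X_0$. Denote by $a\mapsto a^*$ the adjoint with respect to the scalar product $\omega(-,J-)$. A bilinear form $\omega(a-,-)$ is a positive $(1,1)$-form if and only if $a$ commutes with $J$ and is self-adjoint and positive definite. Write $h=\omega(a-,-)$.

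Let $\sA\subset\End(H)$ be the commutant of the monodromy. It is stable under the adjoint with respect to $\omega$. By the theorem of the fixed part applied to $\sX\times_S\sX$, it is stable under conjugation by $J$. Hence it is stable under $*$.

Let $a'$ be the orthogonal projection of $a$ onto $\sA$ for the scalar product $\Tr(xy^*)$. Then $a'$ is self-adjoint and commutes with $J$. If $e\in\sA$ is the spectral projector of $a'$ for an eigenvalue $\lambda$, then
\[ \lambda\Tr(e)=\Tr(a'e)=\Tr(ae)>0\,.\]
Therefore $h'=\omega(a'-,-)$ is an invariant positive $(1,1)$-form.

The trace form $\Tr(xy)$ is nondegenerate on $\sA$. Hence $h'$ is the unique invariant bilinear form that agrees with $h$ on the invariant tensors in $H\otimes H$. This characterisation is defined over $\Q$, so $h'$ is rational. By the theorem of the fixed part, $h'$ has type $(1,1)$ on every fibre. Being nondegenerate it has constant signature, and so it polarises every fibre.
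\end{proof}

\end{document}
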